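# Zilber's exponential-algebraic closedness conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every free and rotund subvariety of $\mathbb C^3\times(\mathbb C^*)^3$ meets the graph of exponentiation. In every dimension we prove Zariski density of the intersection for large classes of varieties whose additive projection is a hypersurface or a curve. This resolves two problems raised by Mantova and Masser. Using exponential derivations, we deduce Zilber's quasiminimality conjecture for existential formulas with at most three exponentials.

## 1. Introduction

Let $G_n=\mathbb C^n\times(\mathbb C^*)^n$, with coordinates $(z,w)$ and projection $\pi(z,w)=z$. An *exponential point* is a point $(z,e^z)$. Throughout, $V\subseteq G_n$ is a closed irreducible subvariety.

- $V$ is *free* if, for every nonzero $k\in\mathbb Z^n$, both $k\cdot z$ and $w^k$ are nonconstant on $V$.
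- $V$ is *rotund* if, for every subgroup $\Lambda\le\mathbb Z^n$, the functions $k\cdot z,\ w^k$ $(k\in\Lambda)$ have transcendence degree at least $\operatorname{rank}\Lambda$ on $V$.

**Conjecture** (Zilber [Zi]). *Every free and rotund $V$ contains an exponential point.*

Bays and Kirby [BK] showed that this implies Zilber's quasiminimality conjecture: every subset of $\mathbb C$ definable in $(\mathbb C,+,\cdot,\exp)$ is countable or co-countable.

### Previous results

See [AG] for a survey and [As] for the recent status.

- Brownawell and Masser [BM] proved the conjecture, with Zariski density, when $\dim\pi(V)=n$. Another proof is in [AKM].
- Mantova and Masser [MM] proved it when $\dim\pi(V)=1$, and hence for $n\le2$.
- Gallinaro [Ga], extending work of Zilber, proved it for products $L\times W$ with $L$ linear.
- Boxall [Bo] proved quasiminimality for formulas consisting of existential quantifiers followed by one equation.

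Mantova and Masser single out $n=3$, $\dim\pi(V)=2$ as the simplest remaining case, with the example
$$e^{x}+e^{x^2-y^2}=x,\qquad e^{y}+e^{x^2-y^2}=-y .$$
They also leave open the Zariski density of exponential points for $n=2$, even for the surface $z_1^9+z_2^9=1,\ w_1+w_2=1$.

### New results

Subtori of $(\mathbb C^*)^n$ act on $G_n$ by multiplying $w$.

**Theorem A.** *Let $n\le3$ and let $V\subseteq G_n$ be free and rotund. Then $V$ contains an exponential point. The exponential points are Zariski dense in $V$, except possibly when $n=\dim V=3$ and $V$ is invariant under a one-dimensional subtorus $T$. In that case their image in $V/T$ is Zariski dense.*

The main step holds for all $n$. Put
$$\Lambda(V)=\{k\in\mathbb Z^n: w^k\text{ is algebraic over }\mathbb C(z)\text{ on }V\}.$$

**Theorem B.** *Let $V\subseteq G_n$ be free of dimension $n$. Its exponential points are Zariski dense in each of the following cases.*

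1. *$\dim\pi(V)=n-1$, and the functions $k\cdot z$, for $k$ in a basis of $\Lambda(V)$, are algebraically independent.*
2. *$\dim\pi(V)=1$, and $V$ is not invariant under a nontrivial subtorus.*

The independence condition in (1) is automatic if $\operatorname{rank}\Lambda(V)\le1$. Thus (1) covers both examples above.

**Theorem C.** *A subset of $\mathbb C$ defined in $(\mathbb C,+,\cdot,\exp)$ by an existential formula with at most three occurrences of $\exp$ is countable or co-countable.*

The formula may have parameters, nested exponentials, and any number of variables, equations and inequations. Neither conjecture is proved here in full generality.

### Method

Kirby [Ki] applied Ax's theorem to the forms $dz_j-dw_j/w_j$ to construct exponential derivations and to prove a weak Schanuel property. In §3 we use the primitives of such forms as coordinates at infinity. The one way our construction can fail yields a linear relation between the forms, which Ax's theorem excludes. In §6, Kirby's derivations remove the exception in Theorem A over a generic parameter.

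Solving near large lattice points comes from [BM, AKM]. The use of irrational slopes and of the toric boundary is inspired by [Ga]. The divided differences in Lemma 3 are in the style of Dörge's proof of Hilbert irreducibility. The extension of embeddings in §6 follows the pattern of [Zi, BK].

## 2. Quoted results

**Ax's theorem** [Ax, Theorem 3]. Let a field of characteristic zero carry a set of derivations with common constant field $C_0$. Suppose $y_j\neq0$ and $Dy_j=y_jDx_j$ for all $j$ and all these $D$. Then
$$\operatorname{td}(x,y/C_0)\ge\operatorname{ldim}_{\mathbb Q}(x/C_0)+\operatorname{rank}(Dx_j).$$

**Kirby's theorems** [Ki, Theorems 1.1 and 1.2, Remark 3.4]. Every countable subset of $\mathbb C$ lies in a countable algebraically closed field $K$, closed under $\exp$ and all logarithms, with the following properties.

- **(K1)** If $r\ge1$ and $x_1,\dots,x_r$ are $\mathbb Q$-linearly independent modulo $K$, then $\operatorname{td}(x,e^x/K)\ge r+1$.
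- **(K2)** For each $t\notin K$ there is a derivation $\partial$ of $\mathbb C$ with $\partial K=0$, $\partial t=1$, and $\partial e^a=e^a\partial a$ for all $a$.

**Brownawell–Masser** [BM, Proposition 2; for density see MM, §1]. If $\dim\pi(V)=n$, the exponential points are Zariski dense in $V$.

**Ritt's theorem** [Ri]. If a quotient of two finite sums $\sum c_je^{\alpha_ju}$ with constant coefficients is entire, it is again such a sum.

The group $\mathrm{GL}_n(\mathbb Z)$ acts on $G_n$, preserving exponential points, freeness and rotundity. All coordinate changes below are of this kind unless otherwise stated.

## 3. Proof of Theorem B(1)

In this section we rescale $z$ so that exponential points satisfy $w=\mathbf e(z):=\exp(2\pi\mathrm iz)$. We write $L=(2\pi\mathrm i)^{-1}\log$. Fix a nonzero regular function $f$ on $V$. We must find an exponential point at which $f\ne0$.

### 3.1. Three cases

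The subgroup $\Lambda(V)$ is primitive, so we may assume it is $\mathbb Z^l\times0$. Put $m=n-l\ge1$, and write $z=(x,y)$ and $w=(g,v)$, where $x,g$ have length $l$. For a vector $y$ of length $m$, let $\hat y$ denote its first $m-1$ coordinates. Later coordinate changes affect only $(y,v)$.

Let $E$ be the algebraic closure of $\mathbb C(z)$ in $\mathbb C(V)$. Then $g_j\in E$, and $\mathbb C(V)/E$ defines a smooth projective curve $\mathcal C$ over $\overline E$. For $q\in\mathcal C$ put
$$r_q=\operatorname{ord}_q(v)\in\mathbb Z^m.$$
Only finitely many $r_q$ are nonzero. They span $\mathbb Q^m$, because $v^k$ is nonconstant on $\mathcal C$ for each $k\ne0$.

Let $P(x,y)$ be the irreducible equation of $\overline{\pi(V)}$. By hypothesis it involves $y$. Fix an integer $Q>\deg P$, and give $x$ weight $1$ and $y$ weight $Q$. The leading weighted part $P^*$ is homogeneous of positive degree in $y$.

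Choose $q_0$ such that the derivative of $P^*$ in the $y$-direction $r_{q_0}$ is nonzero. Change coordinates so that $r_{q_0}$ is a positive multiple of $e_m=(0,\dots,0,1)$. Then $P^*$ involves $y_m$. Hence near a general real point $b=(p,s)\in\mathbb R^l\times\mathbb R^{m-1}$ there is a holomorphic function $\zeta_0$ with
$$P^*(p,s,\zeta_0(p,s))=0.$$
We can arrange one of the following.

- **Case I.** $\operatorname{Im}\zeta_0>0$ near a real point.
- **Case II.** $\zeta_0$ is real at real points, and $\partial_s\zeta_0\notin\mathbb Q^{m-1}$ at a dense set of real points of its domain.
- **Case III.** $y_m$ divides $P^*$, and $\zeta_0=0$.

Indeed, if $\zeta_0$ is nonreal at a real point, then it or $-\zeta_0(p,-s)$ gives Case I. Otherwise Case II holds unless $\partial_s\zeta_0$ is a constant rational vector $\xi$. In that event $\zeta_0=\xi\cdot s$ by homogeneity, and a further coordinate change gives Case III. The point $q_0$ is needed only in Case I.

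Next we choose a function $t=v^k$ on $\mathcal C$. In Cases I and III take $k=e_m$. In Case II put $\lambda=(-\partial_s\zeta_0,1)$ at some real point, and choose $k\in\mathbb Z^m\setminus0$ with
$$(\lambda\cdot r_q)(k\cdot r_q)>0\quad\text{whenever }k\cdot r_q\ne0. \tag{1}$$
To do so, approximate $\lambda$ by a rational vector orthogonal to all those $r_q$ that are orthogonal to $\lambda$, and clear denominators. Condition (1) persists at nearby real points.

### 3.2. Spreading out

Choose distinct $c_1,\dots,c_N\in\overline E^*$, with $N\ge1$, that include every finite nonzero value of $t$ at a ramification point of $t$, or at a zero or pole of $f$ or some $v_j$.

The tuple $(x,\hat y)$ is a transcendence basis of $E$. After a finite extension of $E$ and removal of a hypersurface, we obtain:

- an irreducible finite étale cover $Y$ of $\{\Delta(x,\hat y)\ne0\}\subseteq\mathbb C^{n-1}$, on which $y_m$ is regular and the $g_j,c_i$ are units;
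- a finite étale cover $\mathcal W$, of degree $D_0$, of
$$\{(a,t)\in Y\times\mathbb C^*:t\ne c_i(a)\text{ for all }i\},$$
on which the $v_j$ are units with $v^k=t$, such that $(x,y,g,v)$ maps $\mathcal W$ into $V\setminus\{f=0\}$.

Shrinking $Y$, we may also assume the following for every fibre $\mathcal W_a$. The order vectors of $v$ at places over $t=0$ are exactly the $r_q$ with $k\cdot r_q>0$. Those over $t=\infty$ are exactly the $r_q$ with $k\cdot r_q<0$.

### 3.3. Coordinates at infinity

Choose a real point $b_0=(p_0,s_0)$ in the domain of $\zeta_0$ at which the leading weighted part of $\Delta$ is nonzero. In Case II also require (1) and $\partial_s\zeta_0(b_0)\notin\mathbb Q^{m-1}$. Let $U$ be a small polydisc about $b_0$, which we shrink when necessary. All estimates are for real $R\to\infty$ and are uniform on $U$.

Substitute $(x,\hat y)=(Rp,R^Qs)$. The cover $Y$ pulls back to an unramified cover of $U\times\{|R|>R_0\}$, which becomes trivial on putting $R=\varepsilon^{-N_0}$ for some integer $N_0\geq 1$. On each sheet, regular functions on $Y$ have the form $\varepsilon^{a}\Phi(b,\varepsilon)$, with $a\in\mathbb Z$ and $\Phi$ holomorphic. For units we can take $\Phi$ nowhere zero.

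After normalisation, $P(Rp,R^Qs,R^QZ)$ tends to $P^*(p,s,Z)$. By Hurwitz's theorem we can therefore choose a sheet on which $R^{-Q}y_m\to\zeta_0$.

On this sheet, $R^{-1}Lg$ is a holomorphic function of $(b,\varepsilon,\varepsilon\log\varepsilon)$ that vanishes when the last two arguments vanish. By the inverse function theorem we can take $p-R^{-1}Lg$ as a new coordinate, again called $p$. This gives open embeddings $a_R:U\to Y$ on which
$$x-Lg=Rp,\qquad \hat y=R^Qs,\qquad \zeta:=y_m=R^Q\bigl(\zeta_0(b)+O(R^{-2\eta})\bigr) \tag{2}$$
for some $\eta\in(0,1/4)$.

Let $\mathcal R$ be the ring of functions $\varepsilon^{a}\Phi(b,\varepsilon,\varepsilon\log\varepsilon)$ with $a\in\mathbb Z$ and $\Phi$ holomorphic. It contains the pullbacks of regular functions on $Y$ and of logarithms of units, and it is closed under differentiation in $b$. Taking the lowest homogeneous part of $\Phi$ in its last two arguments, we see that every nonzero element of $\mathcal R$ has the form
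$$\mu(R)\bigl(\chi(b)+o(1)\bigr),\qquad \mu(R)=R^\alpha(\log R)^\beta,\quad \chi\not\equiv0\text{ holomorphic}. \tag{3}$$

Put $\gamma_i=Lc_i$. Then $\gamma_i=\mathrm i\alpha_i\log R+\gamma_i^0(b)+o(1)$, with $\alpha_i$ real and $\gamma_i^0$ holomorphic. Define
$$B(b)=\bigcup_i\bigl(\gamma_i(b)+\mathbb Z\bigr),\qquad \theta_i=\operatorname{Im}\gamma_i(b_0),\qquad\delta=\frac1{100N}.$$
The dependence on $R$ is suppressed. Shrink $U$ so that $|\gamma_i(b)-\gamma_i(b_0)|<\delta$. There is then a real $u_0$ such that the strip
$$S=\{u:|\operatorname{Re}u-u_0|<\delta\}$$
has distance at least $\delta$ from every $B(b)$.

### 3.4. Branches

For $u\notin B(b)$, lift $(b,u)\mapsto(a_R(b),\mathbf e(u))$ locally to $\mathcal W$, and put $h(b,u)=Lv\in\mathbb C^m$. We call any such $h$ a *branch*. It satisfies $k\cdot h-u\in\mathbb Z$. Branches continue along all paths on which $u\notin B(b)$. Translating $u$ by an integer, or $h$ by an integer vector, gives another branch.

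By (2), it suffices to find $R,b,u$ and a branch $h$ with
$$Rp\in\mathbb Z^l,\qquad R^Qs-\hat h(b,u)\in\mathbb Z^{m-1},\qquad \zeta(b)-h_m(b,u)\in\mathbb Z. \tag{4}$$

**Lemma 1.** *The following hold for all branches, with constants independent of $R$.*

(a) *If $\operatorname{dist}(u,B(b))\ge\delta'>0$, all first derivatives of $h$ are $O_{\delta'}(1)$.*

(b) *If $\operatorname{dist}(u,B(b))\ge R^{-M}$, then $\operatorname{Im}h=O_M(|\operatorname{Im}u|+\log R)$.*

(c) *Let $I$ be a component of $\mathbb R\setminus\bigcup_i[\theta_i-1,\theta_i+1]$. A branch on $U\times\{\operatorname{Im}u\in I\}$ satisfies*
$$|\partial_uh-\nu|\le C\exp\bigl(-c\operatorname{dist}(\operatorname{Im}u,\partial I)\bigr)$$
*for some $\nu$ in a fixed finite subset of $\mathbb Q^m$. On the top component, the possible $\nu$ are exactly the $r_q/(k\cdot r_q)$ with $k\cdot r_q>0$. On the bottom component they are those with $k\cdot r_q<0$.*

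*Proof.* (a) Use the algebraic coordinates $(x/R,\ \hat y/R^Q,\ t/t_0)$, where $t_0$ is the value of $t$ at the given point. Each $v_j$ is holomorphic and nonzero on a polydisc whose radius depends only on $\delta'$.

On a coordinate disc, $v_j$ is either constant or takes each value at most $D_1$ times. Here $D_1$ is independent of $R$, because fibres in an algebraic family have boundedly many isolated points. So the image of $Lv_j$ contains no disc of radius greater than $D_1$, and Bloch's theorem bounds its derivative at the centre. The change to the coordinates $(b,u)$ has bounded derivatives.

(b) Both $v_j$ and $v_j^{-1}$ are integral over $\mathcal O(Y)[t^{\pm1},\prod_i(t-c_i)^{-1}]$. Each element of $\mathcal O(Y)$ has size at most $R^{O(1)}$, and
$$|t-c_i|=|c_i|\,|\mathbf e(u-\gamma_i)-1|\ge R^{-O_M(1)}.$$
The usual bound for roots of monic polynomials proves (b).

(c) Put $D=D_0!$. On this simply connected domain $v$ has period $D$ in $u$, so $h(b,u+D)-h(b,u)=D\nu\in\mathbb Z^m$ for some $\nu$. Thus $\partial_uh$ is periodic with mean $\nu$, and it is bounded by (a). This leaves finitely many possible $\nu$. Cauchy's inequalities for the Laurent expansion in $\mathbf e(u/D)$ give the estimate. On a half-plane, $\nu=\operatorname{ord}(v)/\operatorname{ord}(t)$ at the corresponding place over $0$ or $\infty$. ∎

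Unless stated otherwise, $(\kappa_0,\kappa)$ is an integer vector nearest to $(Rp_0,R^Qs_0)$, and $p=\kappa_0/R$. This gives the first condition in (4).

### 3.5. Case I

On the top half-plane take a branch corresponding to $q_0$, so that $\nu=e_m$. By Lemma 1, after adding an integer vector we have $\hat h=O(\log R)$ throughout that half-plane. Since $\operatorname{Im}\zeta\ge cR^Q$, the map
$$s\longmapsto R^{-Q}\bigl(\kappa+\hat h(b,\zeta(b))\bigr) \tag{5}$$
is defined on a fixed closed polydisc about $s_0$ and maps it into itself. By Brouwer's theorem it has a fixed point, which satisfies (4) with $u=\zeta(b)$.

### 3.6. Case II

Put $\xi=\partial_s\zeta_0(b_0)$, $\lambda=(-\xi,1)$ and $T=R^{Q-\eta}$. By (2) and Cauchy's estimates,
$$R^{-Q}\partial_s\zeta=\xi+O(R^{-\eta})\quad\text{when }b-b_0=O(R^{-\eta}). \tag{6}$$

Take a branch on $U\times S$, normalised so that $h=O(|u|+\log R)$. For $u\in S$ with $|u|<2T$, the contraction principle gives a holomorphic solution $s(u)=s_0+O(R^{-\eta})$ of
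$$R^Qs=\kappa+\hat h(p,s,u).$$
Put $\varphi(u)=\zeta(p,s(u))-h_m(p,s(u),u)$. By (6),
$$\varphi=\zeta(p,R^{-Q}\kappa)-\lambda\cdot h+o(T),\qquad \varphi'=-\lambda\cdot\partial_uh+O(R^{-\eta}). \tag{7}$$

The first term on the right has imaginary part $o(T)$, since $\zeta_0$ is real at real points. Lemma 1 gives $h(b,u_0\pm\mathrm iT)=\pm\mathrm iT\nu^\pm+O(\log R)$, and $\lambda\cdot\nu^\pm>0$ by (1). Hence
$$\operatorname{Im}\varphi(u_0\pm\mathrm iT)\to\mp\infty.$$
So the line $\operatorname{Re}u=u_0$ contains a segment $J$ on which $0\le\operatorname{Im}\varphi\le1$, with the values $0$ and $1$ at its ends.

**Claim.** *$\max_J|\varphi'|$ does not tend to zero.*

Suppose it does, and fix a large constant $A$. The points of $J$ whose height is within $A$ of some $\theta_i$ contribute $o(1)$ to $\int_J|\varphi'|\,|du|$.

At any other point of $J$, Lemma 1(c) and (7) give $|\lambda\cdot\nu|\le O(e^{-cA})+o(1)$. There are finitely many possible $\nu$, so $\lambda\cdot\nu=0$ if $A$ is large. By (1), these points lie over the bounded components $I$, whose total length is $O(\log R)$. By Lemma 1(c) and (7), they contribute
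$$O(e^{-cA})+O(R^{-\eta}\log R).$$
Thus the integral is eventually less than $1$, contradicting the choice of $J$. This proves the claim.

Pass to a sequence $R\to\infty$ with points $u_R\in J$ such that $|\varphi'(u_R)|\ge c>0$. Put $b_R=(p,s(u_R))$. After passing to a subsequence:

- $\varphi(u_R)$ converges modulo $\mathbb Z$ to some $\varphi_0$;
- $B(b_R)-u_R$ converges locally to a set $B_\infty$ that is finite modulo $\mathbb Z$ and does not contain $0$;
- $H_R(u)=h(b_R,u_R+u)-h(b_R,u_R)$ converges near $0$ to some $H(u)$.

By Lemma 1(a) and Vitali's theorem, the last convergence persists under continuation along every path in $\mathbb C\setminus B_\infty$. By (7), the function $\Phi=\varphi_0-\lambda\cdot H$ is nonconstant.

Since $\operatorname{Im}h=-(2\pi)^{-1}\log|v|$, the function $\operatorname{Im}H_R$ has at most $D_0$ germs over each point modulo $\mathbb Z$. The same follows for $\operatorname{Im}H$. As $\lambda$ is real, $\operatorname{Im}\Phi$ is therefore a nonconstant single-valued harmonic function on a connected finite cover of $(\mathbb C\setminus B_\infty)/\mathbb Z$.

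This cover is a compact Riemann surface with finitely many points removed. So $\operatorname{Im}\Phi$ is unbounded above and below, and it has a zero. Hence some continuation of $\Phi$ to a small disc $\mathbb D\Subset\mathbb C\setminus B_\infty$ has a real interval in its image. Since $\xi\notin\mathbb Q^{m-1}$, the group $\xi\cdot\mathbb Z^{m-1}+\mathbb Z$ is dense in $\mathbb R$. Fix $\kappa'\in\mathbb Z^{m-1}$ such that $\Phi+\xi\cdot\kappa'$ takes an integer value on $\mathbb D$.

The corresponding continuation of $h(b,u_R+u)$ is defined, with bounded derivatives, for $u\in\mathbb D$ and $b$ within a fixed small distance of $b_R$. Solve
$$R^Qs=\kappa+\kappa'+\hat h(p,s,u_R+u)$$
by contraction. The solution is holomorphic in $u$ and satisfies $R^Q(s-s(u_R))=\kappa'+\hat H(u)+o(1)$. Along it, (6) gives
$$\zeta-h_m=\varphi(u_R)+\xi\cdot\kappa'-\lambda\cdot H(u)+o(1).$$
By Hurwitz's theorem this takes an integer value for large $R$. So (4) holds.

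### 3.7. Case III

Now $t=v_m$, and both $\zeta$ and $\partial_s\zeta$ are $O(R^{Q-2\eta})$. We take $u=\zeta(b)$. It suffices to find a fixed point of a map (5), for some branch and some integer vector $\kappa$.

Put $\psi_i=\zeta-\gamma_i$. Each $\phi\in\{\zeta,\psi_1,\dots,\psi_N\}$ is either independent of $s$ or, by (3), satisfies
$$\phi(p,s)-\phi(p,s_0)=\mu_\phi(R)\bigl(\chi_\phi(p,s)+o(1)\bigr). \tag{8}$$
Moving $p_0$ slightly, we may assume that each $\chi_\phi(p_0,\cdot)$ is nonconstant.

#### Case IIIa: $\zeta$ depends on $s$ and $\mu_\zeta\to\infty$

Take a branch $h$ on $U\times S$. For $\sigma$ in a small real ball about $s_0$, consider the equation for a real vector $\tau$:
$$\tau=R^{-Q}\operatorname{Im}\hat h\bigl(b,\ u_0+\mathrm i\operatorname{Im}\zeta(b)\bigr),\qquad b=(p,\sigma+\mathrm i\tau).$$
By Lemma 1, the right side and its $\tau$-derivative are $O(R^{-2\eta})$. So there is a solution $\tau(\sigma)=o(1)$, continuous in $\sigma$. By (8), the resulting values of $\zeta$ form a connected set whose diameter tends to infinity.

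Consider closed discs of a common radius at most $2\delta$ about the points of a set $B(b)$. A component of their union contains at most $N$ discs. Otherwise it would contain a connected family of $N+1$ discs, two of whose centres differ by a nonzero integer, although $4N\delta<1$.

Applying this to $B(b_0)$, we find one of the above points $b_1=(p,s_1)$ for which $u_1=\zeta(b_1)$ has distance at least $\delta$ from $B(b_1)$.

Join $u_0+\mathrm i\operatorname{Im}u_1$ horizontally to the nearest integer translate of $u_1$, making detours around the discs of radius $\delta/(4N)$ about $B(b_1)$. Their components have diameter at most $\delta/2$, so they enclose neither endpoint, and the path has bounded length. Continue $h$ along it and translate $u$ by an integer. By Lemma 1(a) we obtain a branch $h^*$ at $(b_1,u_1)$ with
$$\operatorname{Im}\bigl(R^Qs_1-\hat h^*(b_1,u_1)\bigr)=O(1).$$

Choose a new $\kappa\in\mathbb Z^{m-1}$ within $O(1)$ of $R^Qs_1-\hat h^*(b_1,u_1)$. On a ball $|s-s_1|\le CR^{-Q}$, both $\zeta(b)$ and $\hat h^*(b,\zeta(b))$ vary by $o(1)$. For a large fixed $C$, the map (5) formed with $h^*$ therefore sends this ball into itself, and it has a fixed point.

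#### Case IIIb: $\zeta$ is independent of $s$, or $\mu_\zeta$ is bounded

We must keep every $\psi_i$ away from $\mathbb Z$. This is where freeness and Ax's theorem enter.

**Lemma 2.** *For fixed large $R$, no $\psi_i$ is a polynomial in $p$ alone.*

*Proof.* By freeness, the $g_j$ are multiplicatively independent modulo constants. Enlarge them to such a family that contains a transcendence basis of $\mathbb C(Y)$. Ax's theorem, applied to this family and its logarithms, shows that the $Lg_j$ are algebraically independent over $\mathbb C(Y)$.

If the lemma fails, then $y_m-Lc_i=F(x-Lg)$ on an open subset of $Y$, for some polynomial $F$. Differentiating gives
$$dy_m-dLc_i=\sum_j(\partial_jF)(x-Lg)\,\omega_j,\qquad\omega_j=dx_j-dLg_j.$$
The left side and the $\omega_j$ are rational forms on $Y$. The $\omega_j$ are linearly independent, since $a_R^*\omega_j=R\,dp_j$. Hence each $(\partial_jF)(x-Lg)$ lies in $\mathbb C(Y)$, and so $\partial_jF$ is a constant $\beta_j$. Thus
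$$d(y_m-\beta\cdot x)=dLc_i-\sum_j\beta_j\,dLg_j.$$

On a normal projective model of $Y$, the right side has at most simple poles. The differential of a nonconstant rational function has a pole of order at least two. So both sides vanish.

Taking residues gives $\operatorname{div}c_i=\sum\beta_j\operatorname{div}g_j$. The divisors of the $g_j$ are linearly independent over $\mathbb Q$, so $\beta\in\mathbb Q^l$. Then the constancy of $y_m-\beta\cdot x$ contradicts freeness. ∎

**Lemma 3.** *After moving $p_0$ slightly, there is $M$ with the following property. For all large $R$, some $\kappa_0\in\mathbb Z^l$ with $\kappa_0=Rp_0+O(1)$ satisfies*
$$\operatorname{dist}\bigl(\psi_i(\kappa_0/R),\mathbb Z\bigr)\ge R^{-M}$$
*for every $\psi_i$ that is independent of $s$.*

*Proof.* Consider only these indices $i$. If $l=0$ there are none, by Lemma 2. Put $D=Q+1$. By Lemma 2, for a suitable $a\in\mathbb Z^l$ all the directional derivatives $R^{-D}\partial_a^D\psi_i$ are nonzero elements of $\mathcal R$. Write them as $\mu_i(\chi_i(p)+o(1))$. Since $\psi_i=O(R^Q)$, we have $\mu_i\to0$. Move $p_0$ so that all $\chi_i(p_0)\ne0$, and choose $M$ with $R^{-M}=o(\mu_i)$ for all $i$.

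Let $\kappa^*$ be an integer vector nearest to $Rp_0$, and consider the points $\kappa^*+ja$ for $0\le j\le ND$. If all of them fail, then $D+1$ of them fail for the same $i$. Take the $D$-th divided difference of $j\mapsto\psi_i((\kappa^*+ja)/R)$ at these values of $j$.

It lies within $O(R^{-M})$ of a rational number with bounded denominator. By the integral formula for divided differences, it also equals $\mu_i(\chi_i(p_0)+o(1))/D!$. This tends to zero but is much larger than $R^{-M}$, a contradiction. ∎

Take $p=\kappa_0/R$ from Lemma 3. Each remaining $\psi_i$ has bounded oscillation in $s$. So $\mu_{\psi_i}=O(1)$, and only boundedly many integers $j$ come within distance $1$ of its values. Pass to a subsequence on which the corresponding numbers
$$\bigl(j-\psi_i(p,s_0)\bigr)/\mu_{\psi_i}$$
converge in $\mathbb P^1$. Choose a real $s_1$ near $s_0$ at which each $\chi_{\psi_i}(p_0,s_1)$ differs from these finitely many limits.

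By (8) and Lemma 3, there is $M'$ such that
$$\operatorname{dist}(\zeta(b),B(b))\ge R^{-M'}$$
for $s$ in a fixed polydisc about $s_1$. A branch therefore gives a holomorphic function $s\mapsto\hat h(b,\zeta(b))$ on this polydisc. Its imaginary part is $O(R^{Q-2\eta})$ by Lemma 1(b). After we subtract an integer vector, the Borel–Carathéodory inequality bounds the function itself by $O(R^{Q-2\eta})$ on a smaller closed polydisc.

With $\kappa$ nearest to $R^Qs_1$, the map (5) sends that polydisc into itself and so has a fixed point. If $m=1$ there is no variable $s$, and Lemma 3 already gives (4). This completes the proof of Theorem B(1). ∎

## 4. Proof of Theorem B(2)

We return to the usual exponential. Let $E$ again be the algebraic closure of $\mathbb C(z)$ in $\mathbb C(V)$. It is now the function field of a curve. The kernel of $E[w^{\pm1}]\to\mathbb C(V)$ is generated by an irreducible Laurent polynomial $F$.

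Choose a place of $E$ where $z$ has a pole, with local parameter $1/X$. Write
$$z_j=\alpha_jX^\rho+O(X^{\rho-1}),\qquad\rho\ge1,\quad\alpha\ne0.$$
After a coordinate change, $\alpha_1,\dots,\alpha_m$ are linearly independent over $\mathbb Q$ and the other $\alpha_j$ vanish.

Suppose that a nonzero regular function $f$ on $V$ vanishes at all exponential points. As Laurent polynomials over $E$, $F$ and $f$ are coprime. So for each $j\le m$ the ideal $(F,f)$ contains a nonzero element $P_j$ not involving $w_j$. After substituting $w=e^{z(X)}$, each $P_j$ vanishes at every sufficiently large zero of $F$.

Expand $F$ and the $P_j$ in monomials in $w_1,\dots,w_m$. The expansion of $F$ has at least two terms, since $V$ is not invariant under a subtorus. After the substitution, the nonzero coefficients become finitely many functions $\phi(X)$, holomorphic for large $|X|$ and of order at most $\rho-1$. None vanishes identically, since by Ax's theorem the $e^{z_j}$ are algebraically independent over $E$.

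**Claim.** *There are arbitrarily large $r$ such that, on the annulus $\bigl||X|-r\bigr|\le r^{3/2-\rho}$, all these functions satisfy*
$$\phi'/\phi=O(r^{\rho-7/4}),\qquad\log|\phi|=o(r^\rho). \tag{9}$$

Each $\phi$ is a product of a function meromorphic at infinity and an entire function of order at most $\rho-1$. The entire factors have $O(r_1^{\rho-7/8})$ zeros $a$ with $|a|\le6r_1$. For $r_1/2\le|X|\le3r_1$, the differentiated Poisson–Jensen formula gives
$$|\phi'/\phi|\le O(r_1^{\rho-15/8})+2\sum_a|X-a|^{-1}.$$
The average of $\sum_a\min\bigl(|r-|a||^{-1},r_1^\rho\bigr)$ over $r\in[r_1,2r_1]$ is $O(r_1^{\rho-15/8}\log r_1)$. Choose $r$ for which this sum is at most $r^{\rho-7/4}$. Then every $|r-|a||$ is at least $r^{7/4-\rho}$, and the first estimate in (9) follows.

Consequently $\log|\phi|$ oscillates by $o(r^\rho)$ on the annulus. Its maximum on $|X|=r$ lies between $-O(\log r)$ and $o(r^\rho)$. This proves the claim.

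On $|X|=r$, the term of $F$ with exponent $k\in\mathbb Z^m$ has log-modulus $\operatorname{Re}((k\cdot\alpha)X^\rho)+o(r^\rho)$. The numbers $k\cdot\alpha$ are distinct, so no one term is largest on the whole circle. Hence there is a point $X_r$ on the circle where two terms share the largest modulus.

Put $X=X_r+u/(\rho X_r^{\rho-1})$, and divide each of $F,P_1,\dots,P_m$ by the value of its largest term at $X_r$. By (9), along a subsequence they converge locally uniformly in $u\in\mathbb C$ to
$$\overline F(e^{\alpha_1u},\dots,e^{\alpha_mu}),\qquad\overline P_j(e^{\alpha_1u},\dots,e^{\alpha_mu}).$$
Here $\overline F$ and $\overline P_j$ are Laurent polynomials over $\mathbb C$. The polynomial $\overline F$ has at least two terms, while $\overline P_j$ is nonzero and does not involve $w_j$.

By Hurwitz's theorem, each zero of the first exponential sum is a zero of all the others. The zeros of a nonzero exponential sum have bounded multiplicity. Ritt's theorem therefore shows that $\overline F$ divides a power of $\overline P_j$ in the group ring of $(\mathbb C,+)$. The same divisibility then holds in the group ring $\mathbb C[w_1^{\pm1},\dots,w_m^{\pm1}]$ of the subgroup generated by the $\alpha_j$.

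So for each $j$, all terms of $\overline F$ have the same exponent of $w_j$. Thus $\overline F$ is a monomial, a contradiction. ∎

## 5. Proof of Theorem A

First suppose that $\dim V=n$. Freeness gives $\dim\pi(V)\ge1$, and the case $\dim\pi(V)=n$ is the Brownawell–Masser theorem. If $n=2$ and $\dim\pi(V)=1$, then $\operatorname{rank}\Lambda(V)\le1$, so Theorem B(1) applies. This proves density for $n\le2$.

Let $n=3$, and suppose that $V$ is not invariant under a nontrivial subtorus. If $\dim\pi(V)=1$, apply Theorem B(2). If $\dim\pi(V)=2$, then $\operatorname{rank}\Lambda(V)\le1$. For otherwise we could take $w_1,w_2$ algebraic over $\mathbb C(z)$, and $V$ would be the product of a surface with the last factor $\mathbb C^*$. So Theorem B(1) applies.

If $V$ is invariant under a one-dimensional subtorus, we may write $V=V''\times\mathbb C^*$, with $w_3$ as the last coordinate. Let $V'\subseteq G_2$ be the closure of the image of $V''$ under $(z_1,z_2,w_1,w_2)$. It is free, and it has dimension two by rotundity. So its exponential points are dense, and $V''\to V'$ is generically finite. Their preimages are therefore dense in $V''$. Each preimage gives an exponential point of $V$ on setting $w_3=e^{z_3}$.

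Finally suppose that $\dim V>n$, and let $Z\subsetneq V$ be closed. A very general hyperplane section $V_1$ is irreducible and is not contained in $Z$. For any prescribed countable family of morphisms $\psi$ it satisfies
$$\dim\psi(V_1)=\min(\dim\psi(V),\dim V-1),$$
because a general hyperplane meets a general fibre of positive dimension. Repeating this, we reach a free and rotund $V_*\not\subseteq Z$ of dimension $n$.

For every one-dimensional subtorus $T$, the image of $V$ in $G_n/T$ has dimension at least $n$. So the image of $V_*$ has dimension $n$, and $V_*$ is not $T$-invariant. By the cases already proved, $V_*$ has an exponential point outside $Z$. ∎

## 6. Proof of Theorem C

Introduce variables for the argument and value of each exponential, and eliminate the other variables by Chevalley's theorem. The set becomes
$$\Sigma=\{t:\exists z\in\mathbb C^3\ \ (t,z,e^z)\in\mathcal D\},$$
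with $\mathcal D$ constructible over a countable field $K$ as in §2. Suppose that $t_1\in\Sigma\setminus K$ and $t_0\notin K$. It suffices to show that $t_0\in\Sigma$.

Take a witness $z$ for $t_1$. Choose $x_1,\dots,x_n$, with $n\le3$, linearly independent over $\mathbb Q$ modulo $K$, such that each $z_j\in K+\sum\mathbb Zx_i$. Let $X\subseteq\mathbb C\times G_n$ be the locus of $(t_1,x,e^x)$ over $K$. There is a dense open $X^\circ\subseteq X$, defined over $K$, such that $(t,x',e^{x'})\in X^\circ$ implies $t\in\Sigma$.

**Step 1: reduction to a free and rotund variety.** Choose $r$ maximal such that, after a coordinate change, both of the following hold.

- The field $F=K(t_1,x_1,\dots,x_r,e^{x_1},\dots,e^{x_r})^{\rm alg}$ has transcendence degree $r+1$ over $K$.
- There is a $K$-embedding $\iota:F\to\mathbb C$ with $\iota t_1=t_0$ and $\iota(e^{x_j})=e^{\iota x_j}$ for $j\le r$.

The value $r=0$ qualifies. If $r=n$ we are done. Otherwise let $V\subseteq G_{n-r}$ be the $\iota$-conjugate of the locus over $F$ of the remaining $x_j$ and $e^{x_j}$. It is rotund by (K1).

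It is also free. Otherwise, after a coordinate change, one of $x_{r+1},e^{x_{r+1}}$ lies in $F$. The other is transcendental over $F$ by (K1). Let $x'$ be $\iota x_{r+1}$ in the first case, and any logarithm of $\iota(e^{x_{r+1}})$ in the second.

Then $\iota x_1,\dots,\iota x_r,x'$ are linearly independent modulo $K$. In the second case this holds because the $e^{x_j}$ are multiplicatively independent modulo $K^*$. By (K1), the corresponding other member of $\{x',e^{x'}\}$ is transcendental over $\iota F$. So $\iota$ extends, contradicting maximality.

The set $X^\circ$ induces a nonempty open subset of $V$. Theorem A finishes the proof unless $r=0$, $n=\dim V=3$, and $V$ is invariant under a one-dimensional subtorus.

**Step 2: the invariant case.** We may now write $X=X''\times\mathbb C^*$, where $\dim X''=3$ and $w_3$ is the last coordinate. Put
$$\mathcal S=\{(t_0,a,e^a):(a,e^a)\in V\}\subseteq X.$$
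By Theorem A, the projection of $\mathcal S$ is dense in $X''$ for the $K$-Zariski topology. If $\mathcal S$ is $K$-dense in $X$, it meets $X^\circ$ and we are done. Otherwise its $K$-closure has a three-dimensional component $Z$ that dominates $X''$.

Take $\partial$ from (K2) with $\partial t_0=1$. For $\sigma\in\mathcal S\cap Z$, the vector $\partial\sigma$ is nonzero, is tangent to $Z$, and is annihilated by all three forms
$$\omega_j=dz_j-dw_j/w_j.$$
These points are $K$-dense in $Z$, so $\omega_1\wedge\omega_2\wedge\omega_3=0$ on $Z$. Hence there is a nonzero $K$-derivation $D$ of $K(Z)$ with $Dw_j=w_jDz_j$.

Let $C_0$ be its constant field. Put $\Lambda=\{k\in\mathbb Z^3:k\cdot z\in C_0\}$ and $d=\operatorname{rank}\Lambda$. Then $w^k\in C_0$ for $k\in\Lambda$. We have
$$\operatorname{td}(K(Z)/C_0)\ge4-d,$$
by Ax's theorem if $d<3$, and because $D\ne0$ if $d=3$. Thus $\operatorname{td}(C_0/K)\le d-1$. In particular $d\ge1$.

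By (K1), the functions $k\cdot z,\ w^k$ $(k\in\Lambda)$ have transcendence degree at least $d+1$ on $X$. Choose a basis of $\Lambda$ in which at most one vector has $k_3\ne0$, and discard the corresponding $w^k$. The remaining functions attached to this basis are defined on $X''$ and have transcendence degree at least $d$. They keep this transcendence degree on $Z$, since $Z$ dominates $X''$. They also lie in $C_0$, so $\operatorname{td}(C_0/K)\ge d$, a contradiction. ∎
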